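\documentclass[12pt,oneside,reqno]{amsproc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[section]
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{On closed hypersurfaces with no mean convex embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 4$ we construct closed hypersurfaces of $\R^{n+1}$ that cannot be re-embedded with nonnegative mean curvature. In fact the homotopy type alone can force the $L^n$ norm of the negative part of the mean curvature to exceed any given bound. The same manifolds do not occur as embedded self shrinkers, or as embedded minimal or constant mean curvature hypersurfaces of $S^{n+1}$.
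\end{abstract}

\maketitle

\section{Introduction.}

A closed embedded hypersurface $M^n\subset\R^{n+1}$ is mean convex if its principal curvatures, taken positive on round spheres, satisfy
\begin{equation}
H=\kappa_1+\dots+\kappa_n\geq 0 .
\end{equation}
This condition is very flexible. Every closed orientable surface has a mean convex embedding in $\R^3$. For $n\geq4$, Lawson and Michelsohn \cite{LM} proved that $M$ is isotopic to a hypersurface with $H>0$ whenever $\pi_1(M)$ surjects onto the fundamental group of the enclosed domain. This covers all simply connected hypersurfaces. Surjectivity is necessary for such an isotopy, but it is a property of the embedding. Their theorem leaves the question of whether every closed hypersurface has \emph{some} mean convex embedding.

The corresponding realization problem for minimal hypersurfaces of the round sphere is well known. Lawson \cite{L1} embedded every closed orientable surface minimally in $S^3$. Hsiang \cite{Hs} asked for new topological types in higher dimensions, and these have been appearing recently, for instance in \cite{CS,KZ,Ko,FT,W}. As Carlotto and Schulz \cite{CS} point out, there is no characterization of the manifolds that occur. To our knowledge, for $n\geq4$ no closed hypersurface was known to be excluded in either problem, or in the analogous one for self shrinkers $\vec H=-\frac12x^\perp$.

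We show that in all of these problems smooth embeddability is not enough. Write $H_-=\max(-H,0)$.

\begin{thm}\label{main}
Let $n\geq4$ and $s\geq1$ be integers. There is a closed connected hypersurface $M\subset\R^{n+1}$ such that every closed smooth $n$-manifold $M'$ homotopy equivalent to $M$ has the following properties.
\begin{enumerate}
\item Every embedding of $M'$ in $\R^{n+1}$ satisfies $\int_{M'}H_-^n\geq s\,n^n|S^n|$.
\item No embedding of $M'$ in $\R^{n+1}$ is a self shrinker.
\item For any metric of positive Ricci curvature on $S^{n+1}$, the mean curvature of every embedding of $M'$ in $S^{n+1}$ takes both signs.
\end{enumerate}
\end{thm}

Letting $s\to\infty$ gives:

\begin{cor}
For each $n\geq4$, infinitely many homotopy types of closed hypersurfaces of $\R^{n+1}$ contain no embedded mean convex hypersurface, no embedded self shrinker, and no embedded minimal or constant mean curvature hypersurface of the round $S^{n+1}$.
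\end{cor}

A closed connected hypersurface of $S^{n+1}=\R^{n+1}\cup\{\infty\}$ bounds two compact domains, its \textbf{sides}. For a side $\Omega$, let $r(\Omega)$ be the least number of elements that generate $\pi_1(\Omega)$ together with the image of $\pi_1(\partial\Omega)$. Following Lawson \cite{L2}, Mramor and Wang \cite{MW} proved that compact self shrinkers in $\R^3$ are unknotted by showing that no cover of a side has disconnected boundary, so that $r=0$ on both sides. We use this idea to restrict the abstract manifold in place of its isotopy class. We build $M$ so that $r\geq s$ on both sides of every embedding.

\section{Proof of Theorem \ref{main}.}

We first fix conventions. Hypersurfaces are smooth, closed and embedded. Homology has integer coefficients unless others are shown, and $\Z_p$ denotes the $p$-adic integers. The homology of a group is always that of the underlying discrete group. If $M$ is oriented, a homomorphism $\pi_1(M)\to G$ carries the fundamental class to a class in $H_n(G)$. This class is zero if the homomorphism extends over a side of $M$.

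All of the geometry is in the next lemma. Part (3) is the argument of Frankel and Lawson \cite{Fr,L2}. Part (2) for $n=2$ is the main lemma of \cite{MW}.

\begin{lem}\label{geom}
Let $\Omega$ be a side of a connected hypersurface $M$ of dimension $n\geq2$.
\begin{enumerate}
\item If $M\subset\R^{n+1}$ and $\Omega$ is bounded, then $\int_MH_-^n\geq r(\Omega)\,n^n|S^n|$.
\item If $M\subset\R^{n+1}$ is a self shrinker, then $r(\Omega)=0$.
\item If $S^{n+1}$ has a metric with $\mathrm{Ric}>0$ and $\vec H$ nowhere points out of $\Omega$, then $r(\Omega)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (2) and (3). In (2) we delete $\infty$, which does not affect $\pi_1$, and use the Euclidean metric. If $r(\Omega)>0$, the universal cover of $\Omega$ has disconnected boundary. Consider the paths in $\Omega$ whose lifts join two different boundary components. Since $M$ is compact, there is a shortest one $\gamma:[0,l]\to\Omega$, of unit speed, with $l>0$. It meets $M$ only at its ends, since otherwise one of two subpaths would be a shorter competitor. So $\gamma$ is a geodesic orthogonal to $M$ at both ends. Summing the second variation of length over a parallel orthonormal normal frame gives
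\[
0\leq-\int_0^l\mathrm{Ric}(\gamma',\gamma')+\langle\vec H,\gamma'(l)\rangle-\langle\vec H,\gamma'(0)\rangle .
\]
In (3) the right side is negative. In (2) it equals $-\frac12\langle\gamma(l)-\gamma(0),\gamma'\rangle=-l/2$. Both are contradictions.

For (1), note that $\langle x,u\rangle$ is a Morse function on $M$ for almost every $u\in S^n$. By Morse theory for manifolds with boundary, $\Omega$ has a handle decomposition with one $j$-handle for each critical point of index $j$ at which $u$ is the inward normal. The dual decomposition builds $\Omega$ from $M$ with no $0$-handles, and its $1$-handles correspond to $j=n$. Hence $u$ is the inward normal at no fewer than $r(\Omega)$ points of the set $C$ where all $\kappa_i<0$. The area formula for the Gauss map and the arithmetic-geometric mean inequality give
\[
r(\Omega)|S^n|\leq\int_C|\kappa_1\cdots\kappa_n|\leq n^{-n}\int_MH_-^n.\qedhere
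\]
\end{proof}

From now on $n\geq4$. By Lemma \ref{geom}, it suffices to find $M$ such that both sides of every hypersurface homotopy equivalent to $M$ have $r\geq s$. We will find a homology class of a group that survives when few generators are adjoined, and realize it by a hypersurface. We then enlarge the fundamental group until the sides of every embedding are forced to kill such a class. The last step rests on the following form of a theorem of Stallings \cite{St}.

\begin{lem}\label{stall}
Suppose a map $X\to X'$ of connected complexes induces an isomorphism on $H^1(\,\cdot\,;\F_p)$ and an injection on $H^2(\,\cdot\,;\F_p)$. Then every homomorphism from $\pi_1(X)$ to a pro-$p$ group extends uniquely to $\pi_1(X')$.
\end{lem}

\begin{proof}
By uniqueness it suffices to treat a finite $p$-group $P$. Take a central subgroup $Z$ of order $p$, and assume the result for $P/Z$. The obstruction to lifting $\pi_1(X')\to P/Z$ to $P$ lies in $H^2(X';\F_p)$ and vanishes on $X$, so it is zero. On each space the lifts form a torsor over $H^1(\,\cdot\,;\F_p)$. So exactly one lift on $X'$ restricts to the given one on $X$.
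\end{proof}

Fix $p\in\{3,5\}$. Put $\lambda=31$, a prime congruent to $1$ modulo $p$, and $R=\Z[1/\lambda]$. Choose a power $N\geq n$ of $p$, and positive integers $a_1,\dots,a_n$ with sum $N$. By Zsigmondy's theorem there is a prime $\ell$ modulo which $\lambda$ has order exactly $N$. In particular $\ell\neq p,\lambda$. Write $\lambda^N-1=mQ$, where $Q$ is a power of $\ell$ and $\ell\nmid m$.

For $d\geq1$ define
\[
G_d=(R^d)^n\rtimes\Z\ \subset\ \widehat G_d=(\Z_p^d)^n\rtimes\Z_p ,
\]
where $\alpha\in\Z_p$ acts on the $i$th summand by $\lambda^{a_i\alpha}$. The group $\widehat G_d$ is pro-$p$. We write its elements as $g=(v_1(g),\dots,v_n(g);\tau(g))$. The group $G_d$ is finitely presented. It has generators $t$ and $x_{ij}$ ($i\leq n$, $j\leq d$), with relations saying that the $x_{ij}$ commute and that $tx_{ij}t^{-1}=x_{ij}^{\lambda^{a_i}}$. Let $T_j\in H_n(G_d)$ be the class of the torus with fundamental group $\langle x_{1j},\dots,x_{nj}\rangle$, and put
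\[
c_d=m(T_1+\dots+T_d)\in H_n(G_d).
\]

\begin{lem}\label{survive}
Let $G^+\subset\widehat G_d$ be generated by $G_d$ and $r$ further elements. Suppose $nr<d$ and $\tau(G^+)\subset\frac1q\Z$, where $p\nmid q$. Then $ec_d\neq0$ in $H_n(G^+)$ for every integer $e$ prime to $\ell$.
\end{lem}

\begin{proof}
The number $\mu=\lambda^{1/q}\in\Z_p$ is a root of the irreducible polynomial $x^q-31$. Since $q$ is prime to $N$, there is $\zeta\in\F_\ell$ with $\zeta^q=\lambda$ and $\zeta^N=1$. So $\mu\mapsto\zeta$ defines a ring homomorphism $\Z[\mu]\to\F_\ell$. Localize the ring of integers of $\Q(\mu)$ at a prime lying over its kernel. This gives a discrete valuation ring $\cO\subset\Q_p$ containing $R$ and $\mu^{\pm1}$, with residue field $\K\supset\F_\ell$.

On $G^+$ we have $v_i(gg')=v_i(g)+\mu^{a_iq\tau(g)}v_i(g')$. Hence the $\cO$-module $\Lambda_i\subset\Q_p^d$ spanned by $v_i(G^+)$ is generated by $\cO^d$ and $r$ vectors. The kernel of $\K^d\to\Lambda_i\otimes_\cO\K$ is a quotient of $\mathrm{Tor}_1^\cO(\Lambda_i/\cO^d,\K)$, so it has dimension at most $r$. Therefore the linear forms on $\K^d$ that factor through $\Lambda_i\otimes\K$ make up a subspace $Z_i$ of codimension at most $r$.

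Take $\phi_i=(\phi_{i1},\dots,\phi_{id})\in Z_i$ and extend it to $\Lambda_i\otimes\K$. Then $\phi_i\circ v_i$ is a $1$-cocycle on $G^+$ with values in $\K$, twisted by the character $\zeta^{a_iq\tau}$. The product of these $n$ characters is trivial, because $\zeta^N=1$. So the cup product of the $n$ cocycles is a class $\omega\in H^n(G^+;\K)$. Restricting to the tori gives
\begin{equation}\label{diag}
\langle\omega,c_d\rangle=\pm m\sum_{j=1}^d\phi_{1j}\phi_{2j}\cdots\phi_{nj}.
\end{equation}
Each $Z_i$ projects onto some $d-r$ of the coordinates, so it contains a vector with at most $r$ zero entries. Choose $\phi_3,\dots,\phi_n$ of this kind. Then \eqref{diag} is a bilinear form in $(\phi_1,\phi_2)$ of rank at least $d-(n-2)r>2r$. It cannot vanish on $Z_1\times Z_2$. Since $\K$ has characteristic $\ell$, the lemma follows.
\end{proof}

The class $c_1$ does die in a group containing $G_1$ with finite index. This lets us realize it by a hypersurface bounding a domain with a finite cover whose boundary is disconnected.

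We will modify hypersurfaces as follows. Let $A$ and $B$ be complementary domains in $S^{n+1}$ with common boundary $M$. To \emph{transfer} a properly embedded arc or $2$-disc is to remove its tubular neighborhood from one domain and add it to the other. Since $n\geq4$, general position and van Kampen's theorem give these facts when $M$ is connected.
\begin{itemize}
\item A loop in $M$ that is null-homotopic in a side is homotopic to the boundary of an embedded disc in that side.
\item The side that loses an arc or a disc keeps its fundamental group.
\item Transferring an arc adds the same free generator to the groups of $M$ and of the receiving side. Transferring a disc divides these two groups by the normal closure of its boundary.
\end{itemize}
Whether or not $M$ is connected, if a map $M\to K(G,1)$ extends over the arc or disc, then the old and new hypersurfaces are bordant over $K(G,1)$. They then have the same class in $H_n(G)$.

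\begin{lem}\label{realize}
There is a connected oriented hypersurface $M_p\subset S^{n+1}$ with a simply connected side, and a homomorphism $\pi_1(M_p)\to G_1$ carrying $[M_p]$ to $c_1$.
\end{lem}

\begin{proof}
Write $G=G_1$, and let $\Gamma=(Q^{-1}R\oplus R^{n-1})\rtimes\Z\supset G$. This group is abstractly isomorphic to $G$. For $I\subset\{1,\dots,n\}$ put $a_I=\sum_{i\in I}a_i$. Since $H_j(R^n)=\Lambda^jR^n$, the Wang sequence gives
\[
H_j(G)=\bigoplus_{|I|=j}R/(\lambda^{a_I}-1)\qquad(j\geq2).
\]
The summands are generated by the coordinate tori. For $j=1$ there is an extra summand $\Z$, generated by $t$. The same formulas hold for $\Gamma$, and the inclusion multiplies the $I$th summand by $Q$ if $1\in I$ and by $1$ otherwise. For $0<|I|<n$ we have $0<a_I<N$, so $\ell\nmid\lambda^{a_I}-1$. Thus $H_j(G)\to H_j(\Gamma)$ is an isomorphism for $j<n$, while $c_1$ maps to zero. Also $G$ normally generates $\Gamma$: the normal closure of $t$ contains $(\lambda^{a_1}-1)Q^{-1}R$, which spans $Q^{-1}R$ together with $R$.

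Let $Y=K(\Gamma,1)$, let $\widetilde Y\to Y$ be the cover corresponding to $G$, and let $X$ be the mapping cone of this cover. By the above, $X$ is $(n-1)$-connected, and $c_1$ is the boundary of a class in $H_{n+1}(X)$. The Hurewicz map $\pi_{n+1}(X)\to H_{n+1}(X)$ is onto, so this class is represented by a map $S^{n+1}\to X$. Make the map transverse to the middle level of the cone, and let $A$ be the preimage of the half containing $Y$. We obtain
\begin{equation}\label{mark}
f:A\to Y\quad\text{and a lift}\quad g:\partial A\to\widetilde Y\ \text{ of } f|_{\partial A},\qquad g_*[\partial A]=c_1 .
\end{equation}
Write $M=\partial A$, and let $B$ be the complementary domain. We keep \eqref{mark} when we transfer into $A$ an arc or disc over which $g$ extends. We also keep it when we transfer out of $A$ an arc or disc over which $g$ extends as a lift of $f$.

\begin{claim}\label{conn}
We may assume that $M$ is connected and that the maps
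\[
\pi_1(A)\to\Gamma,\qquad H_2(A)\to H_2(\Gamma),\qquad\pi_1(M)\to G,\qquad\pi_1(M)\to\pi_1(B)
\]
are onto.
\end{claim}

First add to $A$ disjoint copies of $T^2\times D^{n-1}$ lying in $B$, mapped to the coordinate $2$-tori of $\widetilde Y$. Now $H_2(A)\to H_2(\Gamma)$ is onto. Transfer arcs into $A$ until $A$ is connected.

The group $\Gamma$ is generated by finitely many conjugates $\gamma$ of elements of $G$. For each one, make $f$ constant on a small ball in $A$, and remove from the ball a tubular neighborhood of an unknotted $S^{n-1}$. Redefine $f$ on the rest of the ball so that it factors through a circle and sends the meridian to $\gamma$. On the new boundary component $S^1\times S^{n-1}$, the map $f$ has a lift that factors through a circle. So \eqref{mark} persists, and $\pi_1(A)\to\Gamma$ is now onto.

The cover of $A$ pulled back from $\widetilde Y$ is therefore connected, and $g$ is a section of it over $M$. A path in the cover joining the sections over two components of $M$ projects to an arc over which the lift extends. Transferring such arcs to $B$ makes $M$ connected, and hence also $B$. Finally transfer into $A$ small arcs that $g$ sends to generators of $G$, and arcs representing generators of $\pi_1(B)$. This proves Claim \ref{conn}.

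Let $K_A$ and $K_B$ be the kernels of the maps from $\pi_1(M)$ to $\pi_1(A)$ and $\pi_1(B)$. Let $J$ be the kernel of $\pi_1(A)\to\Gamma$.

\begin{claim}\label{central}
We may assume in addition that $J$ is central.
\end{claim}

Since $\Gamma$ is finitely presented, $J$ is the normal closure of finitely many elements $z_i$. Since $\pi_1(M)\to\pi_1(B)$ is onto, van Kampen's theorem shows that $K_B$ normally generates $\pi_1(A)$. So $\pi_1(A)$ has finitely many generators $\gamma_jy_j\gamma_j^{-1}$ with $y_j\in K_B$. Transfer to $B$ arcs representing the elements $\gamma_j^{-1}z_i\gamma_j$. These elements are then the images of elements $z_{ij}\in\pi_1(M)$ with $g_*z_{ij}=1$. The commutators $[y_j,z_{ij}]$ lie in $K_B\cap\ker g_*$, so they bound discs in $B$ that we may transfer to $A$. This makes each $z_i$ commute with each generator of $\pi_1(A)$. The four surjections persist, which proves Claim \ref{central}.

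Now $\pi_1(A)$ is solvable. In the exact sequence
\[
H_2(\pi_1(A))\to H_2(\Gamma)\to J\to H_1(A)
\]
of the central extension, the first map is onto. So $J$ injects into $H_1(A)$.

By Mayer--Vietoris, $H_1(M)=H_1(A)\oplus H_1(B)$. Represent any class in the second summand by $y\in\pi_1(M)$. Since $H_1(G)\to H_1(\Gamma)$ is injective, $g_*y\in[G,G]$. After multiplying $y$ by commutators we may assume $g_*y=1$. The image of $y$ in $\pi_1(A)$ is then a null-homologous element of $J$, so $y\in K_A$. Hence $K_A\to H_1(B)$ is onto.

It follows that $\pi_1(M)/K_AK_B$, the quotient of $\pi_1(B)$ by the image of $K_A$, is perfect. It is also a quotient of the solvable group $\pi_1(M)/K_A\subset\pi_1(A)$, so it is trivial. Thus finitely many elements of $K_A$ generate $\pi_1(B)$. They bound discs in $A$, and the lift $g$ extends over any disc. Transferring these discs makes $B$ simply connected.
\end{proof}

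In another embedding of $M_p$, the first cohomology could be shared between the two sides, and Lemma \ref{stall} would not apply. We prevent this by passing to a larger group.

Put $b=2$ if $p=3$, and $b=n-2$ if $p=5$. Define
\[
L=G_d\times\Z^b,\qquad P=(\Z/p)^2,\qquad W=L^P\rtimes P ,
\]
where $P$ permutes the factors of $L^P$ by translation. Replacing $L$ by $\widehat L=\widehat G_d\times\Z_p^b$ gives a pro-$p$ group $\widehat W\supset W$.

Let $E=\prod_i(\lambda^{a_i}-1)$, which is prime to $\ell$. For $x=((v;\tau),z)\in L$ put
\begin{gather*}
\theta_1(x)=((Ev;\tau),z),\qquad\theta_2(x)=((0;-\tau),(-z_1,0,\dots,0)),\\
\theta_3(x)=((0;0),(0,-z_2,\dots,-z_b)),
\end{gather*}
and let $\theta_i$ be trivial for $3<i\leq p$. These are endomorphisms of $L$, and the maps they induce on $H_1(L)$ add up to zero. Define $\delta:L\to L^P\subset W$ by $\delta(x)_{(i,j)}=\theta_i(x)$. Below, $\beta$ is the mod $p$ Bockstein.

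\begin{lem}\label{rigid}
There are a finitely presented group $\Pi$ and homomorphisms $\iota:L\to\Pi$ and $\rho:\Pi\to W$ such that:
\begin{enumerate}
\item $\rho\iota=\delta$ and $P\subset\rho(\Pi)$.
\item $H_1(\Pi)=(\Z/p)^k$ for some $k$, so that $\beta$ is injective on $U=H^1(\Pi;\F_p)$.
\item There is an alternating bilinear product $*$ on $U$ with $\xi\cup\eta=\beta(\xi*\eta)$. No proper subspace of $U$ of dimension at least $k/2$ is closed under $*$.
\end{enumerate}
\end{lem}

\begin{proof}
Present $L$ using the above presentation of $G_d$ and a basis of $\Z^b$. In every relator, each generator has exponent sum divisible by $p$.

For a generator $x$, let $x'\in L^P$ have entries $\theta_i(x)$ at $(i,0)$ and $1$ elsewhere. The quotient of $W$ by the normal closure of $P$ is $H_1(L)$, and $x'$ dies there. So there are elements $w_1,\dots,w_h$ of order $p$ generating a subgroup $W_1$ that contains $P$ and every $x'$. Now $\delta(x)$ is a product of $p$ conjugates of $x'$ by elements of $P$, and $pH_1(W_1)=0$. Hence $\delta(x)\in[W_1,W_1]$. Write $\delta(x)=u_x(w_1,\dots,w_h)$, where $u_x$ is a product of commutators.

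Let $F$ be free on $y_1,\dots,y_k$, with $k>h$ even. Given $\epsilon^i_{jj'}\in\{0,\dots,p-1\}$, let $\Pi$ be the quotient of $F$ by the relations
\begin{equation}\label{rel}
y_i^p=\prod_{j<j',\ j'>h}[y_j,y_{j'}]^{\epsilon^i_{jj'}}\qquad(1\leq i\leq k),
\end{equation}
and by the relators of $L$ with each $x$ replaced by $u_x(y_1,\dots,y_h)$. Set $\iota(x)=u_x(y_1,\dots,y_h)$. Set $\rho(y_i)=w_i$ for $i\leq h$ and $\rho(y_i)=1$ for $i>h$. Then (1) and (2) hold.

Let $\xi_i$ be the basis of $U$ dual to the $y_i$, and let $F'=[F,F]$. The group $H^2(\Pi;\F_p)$ injects into $H^2$ of the presentation complex, where we use the standard formula for products (see \cite[\S3.9]{NSW}). On a relator congruent to $\prod y_i^{pe_i}\prod_{j<j'}[y_j,y_{j'}]^{e_{jj'}}$ modulo $[F,F'](F')^p$, the classes $\beta\xi_i$ and $\xi_j\cup\xi_{j'}$ take the values $e_i$ and $e_{jj'}$, up to fixed signs. The relators coming from $L$ lie in $[F',F'](F')^p$, so all these classes vanish on them. Thus $\xi\cup\eta=\beta(\xi*\eta)$, where for $j<j'$
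\[
\xi_j*\xi_{j'}=\pm\sum_i\epsilon^i_{jj'}\xi_i\quad(j'>h),\qquad\xi_j*\xi_{j'}=0\quad(j'\leq h).
\]

So $*$ can be any linear map $\Lambda^2U/\Lambda^2U_0\to U$, where $U_0$ is the span of $\xi_1,\dots,\xi_h$. Take $k$ so large that $\binom{k/2}{2}-\binom h2\geq k+1$, and choose this map uniformly at random. Let $V\subset U$ have codimension $j$, with $1\leq j\leq k/2$. The image of $\Lambda^2V$ in $\Lambda^2U/\Lambda^2U_0$ has dimension at least $k+1$. So $V$ is closed under $*$ with probability at most $p^{-j(k+1)}$. There are at most $p^{jk}$ such subspaces, and $\sum_{j\geq1}p^{-j}<1$. Hence some choice satisfies (3).
\end{proof}

We can now construct $M$. Take $d=25ns$, and use both primes, writing $L_p,\Pi_p,\iota_p$ and so on. Let $c^{(p)}\in H_n(L_p)$ be the image of $c_d$, and let $e^{(p)}\in H_b(L_p)$ be the fundamental class of the factor $\Z^b$.

\begin{lem}\label{build}
There is a connected oriented hypersurface $M\subset S^{n+1}$ with $\pi_1(M)=\Pi_3\times\Pi_5$ whose class in $H_n(\Pi_3\times\Pi_5)$ is
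\begin{equation}\label{class}
\iota_{3*}c^{(3)}+\iota_{5*}c^{(5)}+\iota_{3*}e^{(3)}\times\iota_{5*}e^{(5)} .
\end{equation}
\end{lem}

\begin{proof}
We use three kinds of oriented hypersurfaces. Each has sides labelled $A$ and $B$, and a homomorphism from its fundamental group to $\Pi_3\times\Pi_5$.

First, for each $p$ take $d$ copies of $M_p$. Label the simply connected side $B$ if $p=3$, and $A$ if $p=5$. Map the $j$th copy to $\langle x_{1j},\dots,x_{nj},t\rangle\cong G_1$ by Lemma \ref{realize}, and then to $\Pi_p$ by $\iota_p$.

Second, take a torus $T^n\subset S^{n+1}$ whose first two coordinate circles are null-homotopic in $B$, and whose other coordinate circles are null-homotopic in $A$. Map $\Z^2\times\Z^{n-2}$ by $\iota_3\times\iota_5$. Such a torus comes from the Clifford torus by repeated spinning. Given $T^j\subset S^{j+1}$, remove a ball from one side and form
\[
T^j\times S^1\subset(D^{j+1}\times S^1)\cup(S^j\times D^2)=S^{j+2}.
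\]
The new circle dies in the side that lost the ball, and the old circles die where they did before.

Third, for each generator of $\Pi_p$ take a standard $S^1\times S^{n-1}$, with its circle mapped to that generator. Label its simply connected side $B$ if $p=3$, and $A$ if $p=5$.

Let $M_0\subset S^{n+1}$ be the connected sum of all these pairs, matching the labels and reflecting summands where needed to match orientations. The resulting homomorphism $\psi:\pi_1(M_0)\to\Pi_3\times\Pi_5$ carries $[M_0]$ to \eqref{class}. The group $\pi_1(M_0)$ has a finite generating set $S_3\cup S_5$, where $S_3$ dies in $B$, $S_5$ dies in $A$, and $\psi(S_p)$ generates $\Pi_p$. So $\ker\psi$ is normally generated by finitely many words in $S_3$, finitely many words in $S_5$, and the commutators of elements of $S_3$ with elements of $S_5$. Each of these bounds a disc in one of the sides. Transferring the discs, one at a time, produces $M$.
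\end{proof}

Let $M'\subset S^{n+1}$ be any hypersurface homotopy equivalent to $M$. With a suitable orientation, it has the same fundamental group and the same class \eqref{class}. Three claims finish the proof.

\begin{claim}\label{side}
For each $p\in\{3,5\}$ there is a side $\Omega_p$ of $M'$ such that $\pi_1(M')\to\Pi_p\to\widehat W_p$ extends to a homomorphism $\widehat\rho_p:\pi_1(\Omega_p)\to\widehat W_p$.
\end{claim}

\begin{proof}
Let $\Omega$ and $\Omega'$ be the sides, and use $\F_p$ coefficients. By Mayer--Vietoris, $H^j(M')=H^j(\Omega)\oplus H^j(\Omega')$ for $j=1,2$. By Lemma \ref{rigid}, $H^1(M')=U$. Since $H^2(\Pi_p)$ injects into $H^2(M')$, the Bockstein is injective on $H^1(M')$.

Label the sides so that $V=H^1(\Omega)$ has dimension at least $k/2$. For $\xi,\eta\in V$ write $\xi*\eta=\alpha+\alpha'$, with $\alpha\in V$ and $\alpha'\in H^1(\Omega')$. Then
\[
\beta\alpha'=\xi\cup\eta-\beta\alpha\in H^2(\Omega')\cap H^2(\Omega)=0,
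\]
so $\alpha'=0$. Thus $V$ is closed under $*$, and so $V=U$. Now apply Lemma \ref{stall} to $M'\to\Omega$.
\end{proof}

The other two claims use the transfer \cite[III.9]{Br}. If a homology class of a normal subgroup of finite index dies in the whole group, then the sum of its conjugates, one for each coset, is zero in the subgroup. For a coordinate projection $\mathrm{pr}:L^P\to L$, the definition of $\delta$ gives
\begin{equation}\label{transfer}
\sum_{\sigma\in P}(\mathrm{pr}\circ\sigma\circ\delta)_*=p\sum_{i=1}^p\theta_{i*}.
\end{equation}
This map sends $c^{(p)}$ to $pE^nc^{(p)}$. Since $b\geq2$, it sends $e^{(p)}$ to $pe^{(p)}$.

\begin{claim}\label{many}
$r(\Omega_p)\geq s$.
\end{claim}

\begin{proof}
We drop the subscript $p$. Let $\gamma_1,\dots,\gamma_r$ generate $\pi_1(\Omega)$ together with the image of $\pi_1(M')$. Since $P\subset\rho(\Pi)$, we may multiply the $\gamma_i$ by elements of that image so that $\widehat\rho(\gamma_i)\in\widehat L^P$. Let $C\subset\widehat L^P$ be generated by $L^P$ and the $p^2r$ conjugates of the $\widehat\rho(\gamma_i)$ under $P$. Then $\widehat\rho$ takes values in $C\rtimes P$. Let $G^+$ be the image of $C$ under one coordinate projection followed by $\widehat L\to\widehat G_d$. It is generated by $G_d$ and $p^2r$ further elements.

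Let $(\widetilde\Omega,\widetilde M)$ be the regular cover of $(\Omega,M')$ given by the map to $P$. We have $H_1(\Omega,M';\F_p)=0$, and $\F_p[P]$ has a filtration with trivial quotients. So $H_1(\widetilde\Omega,\widetilde M;\F_p)=0$. Hence the image of $H_1(\widetilde M)$ in $H_1(\widetilde\Omega)$ has finite index $q$ prime to $p$. Composing $\tau$ with any coordinate of $\widehat\rho$ gives a homomorphism $\pi_1(\widetilde\Omega)\to\Z_p$ with integer values on $\pi_1(\widetilde M)$. Its values therefore lie in $\frac1q\Z$. Thus $\tau(G^+)\subset\frac1q\Z$.

The class \eqref{class} projects to $\iota_*c^{(p)}$ in $H_n(\Pi)$. Since $M'$ bounds $\Omega$, the class $\delta_*c^{(p)}$ dies in $C\rtimes P$. By \eqref{transfer}, $pE^nc_d=0$ in $H_n(G^+)$. As $\ell\nmid pE$, Lemma \ref{survive} gives $np^2r\geq d=25ns$. So $r\geq s$.
\end{proof}

\begin{claim}\label{distinct}
$\Omega_3\neq\Omega_5$.
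\end{claim}

\begin{proof}
If the sides were equal, the class \eqref{class} would die in $\widehat W_3\times\widehat W_5$. Apply the transfer to $\widehat L_3^{P_3}\times\widehat L_5^{P_5}$, project to one coordinate in each factor, and then project to $\Z_3^2\times\Z_5^{n-2}$. The first two terms of \eqref{class} go to zero. By \eqref{transfer}, the third goes to $15$ times the fundamental class of the subgroup $\Z^n$. This is not zero. Indeed, $\Q$-linear retractions $\Q_p\to\Q$ give a homomorphism $\Z_3^2\times\Z_5^{n-2}\to\Q^n$ extending the inclusion of $\Z^n$, and $H_n(\Z^n)\to H_n(\Q^n)$ is injective.
\end{proof}

So $\Omega_3$ and $\Omega_5$ are the two sides of $M'$, and both have $r\geq s$. Theorem \ref{main} now follows from Lemma \ref{geom}. \qed

\section{Concluding Remarks.}

Mramor and Wang \cite{MW} prove their surjectivity lemma by minimizing Gaussian area between two boundary components of the universal cover, adapting an argument of Frohman and Meeks \cite{FM}. In Lemma \ref{geom} we minimized Euclidean length between them, in the manner of Frankel, which works in every dimension. Wei and Wylie \cite{WW} have a related weighted Frankel theorem. The count of critical points in Lemma \ref{geom}(1) is the method of Chern and Lashof \cite{CL}.

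On the topological side, embeddings of $3$-manifolds in $S^4$ with $r=0$ on both sides were studied by Hillman \cite{Hi1,Hi2}, who calls them bi-epic and asks when they exist. The gap we exploit is familiar in knot theory: homomorphisms to $p$-groups extend for homological reasons, while surjectivity gives much more. It underlies the distinction between the slice and ribbon obstructions of Casson and Gordon \cite{CG}. Park and Powell \cite{PP} used a fundamental class in the homology of a metabelian group as a ribbon obstruction. The last step of Lemma \ref{survive} is the usual proof, due to Tao, that a diagonal tensor has full slice rank.

For mean convexity the obstruction used here is the only one. By Lemma \ref{geom} and \cite{LM}, a closed connected manifold of dimension $n\geq4$ has a mean convex embedding in $\R^{n+1}$ exactly when some embedding in $S^{n+1}$ has a side with $r=0$. Transferring $r(\Omega)$ arcs out of a side $\Omega$ produces such a side. So our examples acquire mean convex embeddings after a connected sum with enough copies of $S^1\times S^{n-1}$.

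We used $n\geq4$ to embed discs by general position and in Claim \ref{distinct}, and we make no assertion for $n=3$. We also do not determine which manifolds are minimal hypersurfaces of the round sphere. Theorem \ref{main} shows that the surjectivity condition has to be part of the answer, and it would be interesting to know whether anything else is.

\begin{ques}
Let $n\geq4$, and let $M\subset S^{n+1}$ be a connected hypersurface with $r=0$ on both sides. Is $M$ diffeomorphic to an embedded minimal hypersurface of the round sphere, or to an embedded self shrinker?
\end{ques}

\end{document}
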